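\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\let\pa=\partial
\let\al=\alpha
\let\ve=\varepsilon
\let\vp=\varphi
\let\na=\nabla
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\BOm}{\mathbf{\Omega}}
\newcommand{\CD}{\mathcal{D}}
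\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\BS}{{\mathbb{S}^2}}
\newcommand{\BT}{{\mathbb{T}^3}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\Ef}{\mathfrak{E}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[From hard rods to Ericksen-Leslie]
{Rigorous derivation from Onsager's hard rod theory to Ericksen-Leslie theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Ericksen-Leslie system, with unequal Frank constants and the full Leslie stress, as the small Deborah number limit of the Doi-Onsager equation for thin hard rods at high concentration. The proof combines the Hilbert expansion with a static result: at high concentration, the minimizer of Onsager's free energy is unique up to rotations, axially symmetric and nondegenerate.
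\end{abstract}
\maketitle

\section{Introduction}

A suspension of long rigid rods becomes nematic when it is concentrated enough. Onsager \cite{Ons} explained this by the excluded volume of two rods, which is proportional to $|\mm\times\mm'|$ if their directions are $\mm$ and $\mm'$. The corresponding kinetic theory is due to Doi \cite{DE}. On large scales, the same material is described by the continuum theory of Ericksen and Leslie \cite{Eri,Les}. A basic problem is to obtain the second theory from the first.

At the formal level, Straley \cite{Str} computed the Frank constants of hard rods, and Kuzuu-Doi \cite{KD} computed the Leslie coefficients. E-Zhang \cite{EZ} treated inhomogeneous flows, and Degond-Frouvelle-Liu \cite{DFL} allowed a variable density.

The rigorous results known to us all use a simplified interaction. Wang-Zhang-Zhang \cite{WZZ1} justified the small Deborah number limit for the Maier-Saupe kernel $|\mm\times\mm'|^2$ multiplied by an isotropic function of the positions. The limit then has a single elastic constant. Liu-Wang \cite{LW} studied weak solutions for this kernel without flow, and Taylor \cite{Tay} obtained static Oseen-Frank limits for interactions of finite rank in the orientations. In \cite{WZZ2}, the general Ericksen-Leslie system was derived from the Landau-de Gennes theory.

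One reason for the simplification is that the Maier-Saupe equilibria are completely classified \cite{FS,LZZ}. For Onsager's kernel, the bifurcation from the isotropic state was analyzed in \cite{KR,Vol}, and Ball \cite{Ball} showed that there are critical points without axial symmetry. To our knowledge, it was not known at any concentration in the nematic range whether the minimizers are axially symmetric, unique up to rotations, or nondegenerate.

In this work we answer these questions at high concentration, and we justify the Ericksen-Leslie limit for the excluded volume interaction itself. We begin by describing the two theories.

\subsection{Doi-Onsager theory}

A homogeneous state is a probability density $f$ on $\BS$. Its free energy is
\begin{align}\label{eq:Onsager}
\CF_\al[f]=\int_\BS\Big(f\ln f+\frac\al2f\,\CK f\Big)\ud\mm,\qquad
\CK f(\mm)=\int_\BS|\mm\times\mm'|f(\mm')\ud\mm',
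\end{align}
where $\al>0$ is the dimensionless concentration.

Two thin rods of length $\sqrt\ve$ overlap when the difference of their centers lies in a thin slab around the parallelogram $\{\sqrt\ve(s\mm+s'\mm'):|s|,|s'|\le\frac12\}$; see \cite{Str,SDO}. Hence the chemical potential of an inhomogeneous state $f(\xx,\mm)$, $\xx\in\BT=(\BR/2\pi\mathbb Z)^3$, is
\begin{gather}
\mu_\ve[f]=\ln f+\al\CK_\ve f,\qquad \CK_\ve=\CS_\ve\CK\CS_\ve,\label{eq:mu}\\
\CS_\ve f(\xx,\mm)=\int_{-1/2}^{1/2}f(\xx+\sqrt\ve s\mm,\mm)\ud s.\nonumber
\end{gather}
We use the scaling of \cite{EZ,WZZ1}, in which the Deborah number is also $\ve$, and we neglect translational diffusion. The Doi-Onsager system reads
\begin{align}
&\pa_tf+\CT_\vv f=\ve^{-1}\dv_\mm\big(f\na_\mm\mu_\ve[f]\big),\qquad \int_\BS f\ud\mm=1,\label{eq:DO-f}\\
&\pa_t\vv+\vv\cdot\na\vv+\na p=\na\cdot\big(\eta\DD+\zeta M_f\DD\big)+\ve^{-1}\Phi(f,\mu_\ve[f]),\qquad\na\cdot\vv=0.\label{eq:DO-v}
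\end{align}
Here $\eta>0$ and $\zeta\ge0$ are constants, $\DD$ and $\BOm$ are the symmetric and antisymmetric parts of $\na\vv$, and
\begin{align*}
&\CT_\vv f=\vv\cdot\na f+\dv_\mm\big(f(\II-\mm\mm)(\na\vv)\mm\big),\qquad
M_f\DD=\int_\BS f\,(\mm\cdot\DD\mm)\,\mm\mm\ud\mm,\\
&\Phi(f,\mu)=\na\cdot\tau(f,\mu)-\int_\BS f\na\mu\ud\mm,\qquad
\tau(f,\mu)=\int_\BS f\,\na_\mm\mu\otimes\mm\ud\mm.
\end{align*}
We always read $f\pa\mu_\ve[f]$ as $\pa f+\al f\pa\CK_\ve f$. For divergence free $\vv$, integration by parts gives
\begin{align}\label{eq:duality}
\la\CT_\vv f,\mu\ra=\la\vv,\Phi(f,\mu)\ra,
\end{align}
which is the source of the energy law of the system.

\subsection{Ericksen-Leslie theory}

The unknowns are a velocity $\vv$ and a director $\nn\in\BS$. They satisfy
\begin{align}
&\pa_t\vv+\vv\cdot\na\vv+\na p=\na\cdot(\sigma^L+\sigma^E),\qquad\na\cdot\vv=0,\label{eq:EL-v}\\
&\nn\times(\hh-\gamma_1\NN-\gamma_2\DD\nn)=0,\qquad \NN=\pa_t\nn+\vv\cdot\na\nn-\BOm\nn.\label{eq:EL-n}
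\end{align}
The Leslie and Ericksen stresses are
\begin{align*}
&\sigma^L=\al_1(\nn\cdot\DD\nn)\nn\nn+\al_2\NN\otimes\nn+\al_3\nn\otimes\NN+\al_4\DD+\al_5\DD\nn\otimes\nn+\al_6\nn\otimes\DD\nn,\\
&\sigma^E_{ij}=-\frac{\pa E_F}{\pa n_{k,j}}n_{k,i}.
\end{align*}
The molecular field is $\hh=-\delta E_F/\delta\nn$, where $E_F$ is the Oseen-Frank energy
\begin{align*}
E_F={}&\frac{k_1}2(\na\cdot\nn)^2+\frac{k_2}2(\nn\cdot\na\times\nn)^2+\frac{k_3}2|\nn\times(\na\times\nn)|^2\\
&+\frac{k_2+k_4}2\big(\tr(\na\nn)^2-(\na\cdot\nn)^2\big).
\end{align*}

\subsection{Main results: from hard rods to the Ericksen-Leslie system}

Given $F\in C^\infty([-1,1])$, $\nn\in\BS$ and $\ba\perp\nn$, we set
\[
f_\nn=F(\mm\cdot\nn),\qquad e_\ba=F'(\mm\cdot\nn)\,\mm\cdot\ba,\qquad \mathbb V_\nn=\{e_\ba:\ba\perp\nn\}.
\]
Thus $\mathbb V_\nn$ is the tangent space of the family $\{f_\nn\}$.

\begin{definition}\label{def:nondeg}
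A positive, even, nonconstant $F$ is a nondegenerate nematic profile if $f_\nn$ is a probability density such that
\begin{align}\label{eq:critical}
\ln f_\nn+\al\CK f_\nn=\lambda\quad\text{for a constant }\lambda,
\end{align}
and the operator $\CH_\nn=f_\nn^{-1}+\al\CK$ is nonnegative on $L^2(\BS)$ with kernel $\mathbb V_\nn$.
\end{definition}

Our first result concerns the homogeneous energy.

\begin{theorem}\label{thm:static}
There is $\al_0$ such that for every $\al\ge\al_0$, the minimizers of $\CF_\al$ are exactly the functions $f_\nn$, $\nn\in\BS$, for a single nondegenerate nematic profile $F$.
\end{theorem}

The profile determines the macroscopic coefficients. Write $r=\mm\cdot\nn$. Let $S_l=\int_\BS P_l(r)f_\nn\ud\mm$, where $P_l$ is the Legendre polynomial, and let $\CD_\nn=-\dv_\mm(f_\nn\na_\mm\,\cdot\,)$. We define
\begin{align}\label{eq:Frank}
\begin{split}
&k_2=\frac1{96}\int_\BS\frac{F'(r)^2}{F(r)}(1-r^2)^2\ud\mm,\qquad k_1=3k_2,\\
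&k_3=\frac1{24}\int_\BS\frac{F'(r)^2}{F(r)}r^2(1-r^2)\ud\mm,\qquad k_4=k_2,
\end{split}
\end{align}
and, for any unit vector $\ba\perp\nn$,
\begin{align}\label{eq:Leslie}
\begin{split}
&\gamma_1=\int_\BS e_\ba\CD_\nn^{-1}e_\ba\ud\mm>0,\qquad\gamma_2=-S_2,\qquad\al_1=(\zeta-1)S_4,\\
&\al_2=-\frac{S_2+\gamma_1}2,\qquad\al_3=\frac{\gamma_1-S_2}2,\\
&\al_4=\eta+\frac{1-S_2}3+\frac{2(\zeta-1)}{105}(7-10S_2+3S_4),\\
&\al_6=\frac{2(\zeta-1)}7(S_2-S_4),\qquad\al_5=\al_6+S_2.
\end{split}
\end{align}
We denote by $\|\cdot\|_s$ the norm of $H^s(\BT;L^2(\BS))$ or of $H^s(\BT)$. Our second result is the hydrodynamic limit.

\begin{theorem}\label{thm:main}
Let $\al\ge\al_0$ and let $F$ be as in Theorem \ref{thm:static}. More generally, let $\al$ be arbitrary and let $F$ be any nondegenerate nematic profile. Let $(\nn,\vv_0)$ be a smooth solution of \eqref{eq:EL-v}--\eqref{eq:EL-n} on $[0,T]\times\BT$ with the coefficients \eqref{eq:Frank}--\eqref{eq:Leslie}. Fix $J\ge8$ and put
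\[
f_A=f_\nn+\sum_{j=1}^J\ve^jf_j,\qquad\vv_A=\vv_0+\sum_{j=1}^J\ve^j\vv_j,
\]
where the $(f_j,\vv_j)$ are given by Proposition \ref{prop:Hilbert}. Assume that the initial data are smooth, that $f^\ve_{in}\ge0$, $\int_\BS f^\ve_{in}\ud\mm=1$, $\na\cdot\vv^\ve_{in}=0$, and that
\[
\|f^\ve_{in}-f_A(0)\|_3+\|\vv^\ve_{in}-\vv_A(0)\|_3\le E_0\ve^{J+1}.
\]
Then there are $\ve_0,C>0$ such that for $\ve<\ve_0$ the system \eqref{eq:DO-f}--\eqref{eq:DO-v} has a unique solution on $[0,T]$ with
\[
f^\ve\in C([0,T];H^s_\xx L^2_\mm)\cap L^2(0,T;H^s_\xx H^1_\mm),\qquad\vv^\ve\in C([0,T];H^s)\quad\text{for all }s.
\]
It satisfies $f^\ve\ge0$ and $\|f^\ve-f_A\|_3+\|\vv^\ve-\vv_A\|_3\le C\ve^{J-3}$ on $[0,T]$. In particular,
\[
\sup_{t\in[0,T]}\Big(\|f^\ve-F(\mm\cdot\nn)\|_3+\|\vv^\ve-\vv_0\|_3\Big)\le C\ve.
\]
\end{theorem}

\begin{remark}
The relation $k_1=3k_2$ is the one predicted in \cite{Str}, and \eqref{eq:Leslie} has the form found in \cite{KD,EZ}. Parodi's relation $\al_2+\al_3=\al_6-\al_5$ holds, the constants $k_1,k_2,k_3$ are positive, and the Leslie stress is dissipative by \eqref{eq:dissipation} below. For the Cauchy problem under such conditions, see \cite{WW}.
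\end{remark}

\begin{remark}
The threshold $\al_0$ comes from a compactness argument and is not explicit. For smaller $\al$, Theorem \ref{thm:main} is conditional on Definition \ref{def:nondeg}. As in \cite{WZZ1,WZZ2}, the initial data are well prepared.
\end{remark}

We now outline the proofs. After magnification by $\al$, a minimizer of $\CF_\al$ converges to a minimizer of a planar energy with the convex kernel $|y|$. We show that the Hessian of this energy has only two zero modes. The rotation orbit of the minimizer therefore cannot be three-dimensional, and this gives both the axial symmetry and the nondegeneracy. The planar scaling is known in physics \cite{vRM}, and concentration for large $\al$ was studied in \cite{CZ}.

For Theorem \ref{thm:main} we follow the strategy of \cite{WZZ2}. We construct a Hilbert expansion and measure the remainder $\vp$ by the quadratic form of the linearized operator. The time derivative of this form contains a term like
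\[
\frac1\ve\big\la\pa_t(f_\nn^{-1})\vp,\vp\big\ra.
\]
The key idea of \cite{WZZ2} is that such a term vanishes when both factors lie in the kernel, while its mixed part can be absorbed by the dissipation after inverting $\CH_\nn$ outside the kernel.

The hard rod interaction brings two further difficulties. It has infinite rank, and it couples the position with the orientation, so that $\na_\mm$ acting on $\CK_\ve$ produces spatial derivatives. We obtain coercivity from the factorization $\CK_\ve=\CS_\ve\CK\CS_\ve$, Jensen's inequality and a nonlocal inequality of Korn type. The spatial derivatives are compensated by the averaging effect of the two factors $\CS_\ve$.

\medskip
\noindent{\bf Notations.} We write $\mm\mm=\mm\otimes\mm$, $(\na\vv)_{ij}=\pa_jv_i$, $(\na\cdot\sigma)_i=\pa_j\sigma_{ij}$ and $A:B=A_{ij}B_{ij}$. The symmetric and antisymmetric parts of a matrix $\GG$ are $\GG^s$ and $\GG^a$. We use $(\cdot,\cdot)$ for the inner product of $L^2(\BS)$, and $\la\cdot,\cdot\ra$, $\|\cdot\|$ for the inner product and norm of $L^2(\BT\times\BS)$ or $L^2(\BT)$. A function has \emph{zero mean} if its integral in $\mm$ vanishes for every $\xx$. A hat denotes Fourier coefficients in $\xx$, and $\la\xi\ra=1+|\xi|$.

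\section{Minimizers and the linearized operator}

\subsection{Concentration of minimizers}

By the direct method $\CF_\al$ has minimizers, and each of them is positive and solves $\ln f+\al\CK f=\mathrm{const}$; see \cite{Vol,Ball}. In particular $f$ is even. The operator $\CK$ has a Lipschitz kernel and commutes with rotations, so it maps $H^s(\BS)$ to $H^{s+1}(\BS)$. Hence $f$ is smooth. Since $\sqrt2\,|\mm\times\mm'|=|\mm\mm-\mm'\mm'|$, the kernel satisfies the triangle inequality. Consequently
\begin{align}\label{eq:triangle}
\big|\CK f(\mm)-|\mm\times\nn|\big|\le\CK f(\nn)\quad\text{for all }\mm,\nn\in\BS.
\end{align}

\begin{lemma}\label{lem:conc}
Let $\al\ge4$ and let $f$ be a minimizer. Then $\al\min\CK f\le C$, with $C$ independent of $\al$ and $f$. Moreover, if $\al\CK f(\nn)\le C_1$, then for a constant $C_2$ depending only on $C_1$,
\[
C_2^{-1}\al^2e^{-\al|\mm\times\nn|}\le f(\mm)\le C_2\al^2e^{-\al|\mm\times\nn|}.
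\]
\end{lemma}

\begin{proof}
The uniform density on $\{|\mm\times\ee_3|\le1/\al\}$ shows that $\CF_\al[f]\le2\ln\al+C$. Let $\nn$ be a minimum point of $\CK f$, so that $\CK f(\nn)\le(\CK f,f)$. By Jensen's inequality,
\[
\int_\BS f\ln f\ud\mm+\frac\al4\CK f(\nn)\ge-\ln\int_\BS e^{-\frac\al4|\mm\times\nn|}\ud\mm\ge2\ln\al-C.
\]
Thus $\CF_\al[f]\ge2\ln\al-C+\frac\al4\CK f(\nn)$, and the first claim follows. The second follows from \eqref{eq:triangle}, because $f$ is a multiple of $e^{-\al\CK f}$ and $\int_\BS e^{-\al|\mm\times\nn|}\ud\mm$ is comparable to $\al^{-2}$.
\end{proof}

Let $\al=\al^{(j)}\to\infty$, and let $f^{(j)}$ be minimizers with $\al\CK f^{(j)}(\ee_3)\le C$. We parametrize the upper hemisphere by $\mm(y)=\exp_{\ee_3}(y/\al)$, $|y|<\pi\al/2$. Then $\mathrm d\mm=\al^{-2}\jmath(y)\ud y$, where $\jmath=\sin(|y|/\al)/(|y|/\al)\in[2/\pi,1]$. On this disc we define
\[
\rho_j(y)=2\al^{-2}\jmath(y)f^{(j)}(\mm(y)),\qquad\kappa_j(y,y')=\al|\mm(y)\times\mm(y')|,
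\]
and we extend both by zero. Each $\rho_j$ is a probability density on $\BR^2$. Moreover $\kappa_j\le\kappa(y-y')$ and $\kappa_j\to\kappa(y-y')$ locally uniformly, where $\kappa(y)=|y|$. For a probability density $\rho$ on $\BR^2$ with finite first moment and finite entropy, set
\[
\CG[\rho]=\int\rho\ln\rho\ud y+\frac12\iint|y-y'|\rho(y)\rho(y')\ud y\ud y'.
\]

\begin{lemma}\label{lem:limit}
We have $\rho_j\le Ce^{-|y|/2}$. A subsequence converges pointwise to a minimizer $\rho$ of $\CG$, and
\begin{align}\label{eq:planar}
\rho=Z^{-1}e^{-W},\qquad W=\kappa*\rho.
\end{align}
\end{lemma}

\begin{proof}
The bound follows from Lemma \ref{lem:conc}, since $\al|\mm(y)\times\ee_3|\ge2|y|/\pi$. On the disc,
\[
\rho_j=Z_j^{-1}\jmath\,e^{-W_j},\qquad W_j(y)=\al\CK f^{(j)}(\mm(y))=\int\kappa_j(y,y')\rho_j(y')\ud y'.
\]
The functions $W_j$ are $1$-Lipschitz and bounded at the origin, and $C^{-1}\le Z_j\le C$. The Arzel\`a-Ascoli theorem and dominated convergence give a limit satisfying \eqref{eq:planar}. They also give
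\[
\CF_\al[f^{(j)}]-\ln\frac{\al^2}2=\int\rho_j\ln\frac{\rho_j}\jmath\ud y+\frac12\iint\kappa_j\rho_j(y)\rho_j(y')\ud y\ud y'\longrightarrow\CG[\rho].
\]
A bounded density $\sigma$ with compact support corresponds in the same way to even densities on $\BS$, whose shifted energies tend to $\CG[\sigma]$. Hence $\CG[\rho]\le\CG[\sigma]$. Truncation extends this to all admissible $\sigma$.
\end{proof}

\subsection{The planar problem}

\begin{lemma}\label{lem:unique}
Two positive minimizers $\rho_0,\rho_1$ of $\CG$ with finite second moments differ by a translation.
\end{lemma}

\begin{proof}
We use McCann's displacement convexity theorem \cite{Mc}. It provides a map $\Theta$ which pushes $\rho_0$ to $\rho_1$, such that the image $\rho_{1/2}$ of $\rho_0$ under $(\mathrm{id}+\Theta)/2$ is a density whose entropy is at most the average of the entropies of $\rho_0$ and $\rho_1$. The same inequality holds for the interaction term, by the triangle inequality. Since $\CG[\rho_{1/2}]\ge\min\CG$, both are equalities. Therefore $\Theta(y)-\Theta(y')$ is a nonnegative multiple of $y-y'$ for almost every $(y,y')$.

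Choose $y_1\ne y_2$ such that this holds for $(y_1,y_2)$, and for $(y_1,y)$ and $(y_2,y)$ with almost every $y$. Let $y\mapsto\theta y+y_0$, $\theta\ge0$, be the map which agrees with $\Theta$ at $y_1$ and $y_2$. Then $\Theta(y)-\theta y-y_0$ is parallel to both $y-y_1$ and $y-y_2$, so it vanishes almost everywhere. As $\rho_1$ is a density, $\theta>0$. The energy of the dilation of $\rho_0$ by $\theta$ has the form $c_1-2\ln\theta+c_2\theta$. It has only one minimum point, so $\theta=1$.
\end{proof}

The next proof uses the Bochner form of the second variation, which is familiar from optimal transport \cite{CMV}.

\begin{lemma}\label{lem:planar-Hess}
Let $\rho$ be a probability density with finite first moment satisfying \eqref{eq:planar}. Then
\[
Q(g)=\int g^2\rho\ud y+\iint|y-y'|\,(g\rho)(y)\,(g\rho)(y')\ud y\ud y'
\]
is nonnegative on $L^2(\rho)$. It vanishes only if $g\in\mathrm{span}\{\pa_1W,\pa_2W\}$.
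\end{lemma}

\begin{proof}
The function $W$ is convex, $|\na W|\le1$ and $|W-|y||\le W(0)$. Repeated differentiation of \eqref{eq:planar} shows that $W$ is smooth. Since $\rho$ decays exponentially, $Q$ is continuous on $L^2(\rho)$.

Consider first $g$ with $\int g\rho=0$. Let $L=\Delta-\na W\cdot\na$. If $g'\in L^2(\rho)$ is orthogonal to $L(C_c^\infty)$, then $Lg'=0$, and $\int\chi^2|\na g'|^2\rho\le4\int|\na\chi|^2g'^2\rho$ for every cutoff $\chi$. So $g'$ is constant. It follows that $g$ is a limit of functions $-Lw$ with $w\in C_c^\infty$.

For such $w$ we have $\rho Lw=\dv(\rho\na w)$ and
\[
\int(Lw)^2\rho=\int\big(|\na^2w|^2+\na w\cdot\na^2W\na w\big)\rho.
\]
The matrix $\na^2\kappa$ is locally integrable and nonnegative, and $\na^2W=\na^2\kappa*\rho$. Integrating by parts in the double integral and writing $d=\na w(y)-\na w(y')$, we get
\[
Q(Lw)=\int|\na^2w|^2\rho+\frac12\iint d\cdot\na^2\kappa(y-y')\,d\;\rho(y)\rho(y')\ge\int|\na^2w|^2\rho.
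\]
Thus $Q(g)\ge0$. If $Q(g)=0$ and $-Lw_i\to g$, then $\na^2w_i\to0$ in $L^2(\rho)$. Every log-concave probability measure satisfies a Poincar\'e inequality \cite{Bob}, so $\na w_i-b_i\to0$ in $L^2(\rho)$ for some $b_i\in\BR^2$. Hence $b_i\cdot\na W\to g$, and $g$ lies in the stated span.

To treat the remaining direction, let $g_*=3-y\cdot\na W$. Then $g_*\rho=\rho+\dv(y\rho)$, so $\int g_*\rho=1$. The homogeneity of $\kappa$ gives $\kappa*\dv(y\rho)=y\cdot\na W-W$, and therefore
\[
g_*+\kappa*(g_*\rho)=3.
\]
It follows that $Q(cg_*+g)=3c^2+Q(g)$ whenever $\int g\rho=0$. This finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:static}}

It suffices to prove the assertions along a subsequence of an arbitrary sequence $\al\to\infty$ with arbitrary choices of minimizers.

\medskip
{\bf Step 1. Axial symmetry and nondegeneracy.}
After rotations, Lemmas \ref{lem:conc} and \ref{lem:limit} apply. Write $f=f^{(j)}$ and $\CH=f^{-1}+\al\CK$. This operator preserves parity in $\mm$, and it equals $f^{-1}>0$ on odd functions. For even $\vp$, put $\psi(y)=\sqrt{\rho_j(y)}\,(\vp/f)(\mm(y))$. Then
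\[
(\CH\vp,\vp)=\big((1+A_j)\psi,\psi\big)_{L^2(\BR^2)},
\]
where $A_j$ has the kernel $\sqrt{\rho_j(y)}\,\kappa_j(y,y')\sqrt{\rho_j(y')}$. By dominated convergence, $A_j$ tends in the Hilbert-Schmidt norm to the operator $A$ with kernel $\sqrt{\rho(y)}\,|y-y'|\sqrt{\rho(y')}$.

By Lemma \ref{lem:planar-Hess}, the spectrum of $1+A$ lies in some interval $[c,\infty)$ with $0<c\le1$, apart from an eigenvalue $0$ of multiplicity at most two. Hence for large $j$ the spectrum of $1+A_j$ below $c/2$ consists of at most two eigenvalues, counted with multiplicity.

For an antisymmetric matrix $\BOm$, the even function $\vp_\BOm=\BOm\mm\cdot\na_\mm f$ satisfies $\CH\vp_\BOm=0$, by the rotational invariance of the Euler-Lagrange equation. The set $\{\BOm:\vp_\BOm=0\}$ is a Lie subalgebra of $\mathfrak{so}(3)$. It is proper because $f$ is not constant, so its dimension is at most one. The functions $\vp_\BOm$ thus span a space of dimension at least two.

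Comparing the two counts, we see that this space has dimension exactly two, that it equals $\ker\CH$, and that $\CH\ge0$. The subalgebra is then one-dimensional. So $f=F(\mm\cdot\nn)$ for some $\nn$, and $\ker\CH=\mathbb V_\nn$.

\medskip
{\bf Step 2. Uniqueness.}
Let $f^{(j)}$ and $\tilde f^{(j)}$ be two minimizers for the same $\al$. By Step 1, we may assume that both are symmetric about $\ee_3$. Let $\nn$ minimize $\CK f^{(j)}$, and let $\nn'$ be its image under the rotation by $\pi/2$ about $\ee_3$. Then $\nn\cdot\nn'=n_3^2$, and \eqref{eq:triangle} gives
\[
|\nn\times\ee_3|\le|\nn\times\nn'|\le\CK f^{(j)}(\nn)+\CK f^{(j)}(\nn')\le C/\al.
\]
Hence $\al\CK f^{(j)}(\ee_3)\le C$, and likewise for $\tilde f^{(j)}$. Along a subsequence, $\rho_j$ and $\tilde\rho_j$ converge to radial minimizers of $\CG$. By Lemma \ref{lem:unique}, the two limits are the same function $\rho$.

Let $\bar\rho_j=\int_0^1\rho_j^\theta\tilde\rho_j^{1-\theta}\ud\theta$, so that $\rho_j-\tilde\rho_j=\bar\rho_j(\ln\rho_j-\ln\tilde\rho_j)$ on the disc. Put $\psi=(\rho_j-\tilde\rho_j)/\sqrt{\bar\rho_j}$ on the disc and $\psi=0$ outside. We subtract the two Euler-Lagrange equations and integrate against $\rho_j-\tilde\rho_j$. This gives $((1+\bar A_j)\psi,\psi)=0$, where $\bar A_j$ is defined like $A_j$ with $\bar\rho_j$ in place of $\rho_j$. Again $\bar A_j\to A$. The function $\psi$ is radial, whereas the elements of $\ker(1+A)$ are odd. Therefore
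\[
0\ge\big(c-\|\bar A_j-A\|\big)\|\psi\|_{L^2}^2,
\]
and $\psi=0$ for large $j$. \qed

\subsection{The linearized operator}

From now on $\al$ and a nondegenerate nematic profile $F$ are fixed. We write $\vp=\vp^\top+\vp^\bot$ for the orthogonal decomposition in $L^2(\BS)$ with $\vp^\top\in\mathbb V_\nn$. Since $\CK$ is compact,
\begin{align}\label{eq:gap}
(\CH_\nn\vp,\vp)\ge c_0(\vp^\bot,\vp^\bot)\quad\text{for all }\vp\in L^2(\BS).
\end{align}

\begin{lemma}\label{lem:inverse}
{\rm(i)} For $\psi\perp\mathbb V_\nn$ there is a unique $\vp\perp\mathbb V_\nn$ of zero mean such that $\CH_\nn\vp-\psi$ is constant. We denote it by $\CH_\nn^{-1}\psi$. If $\nn$ and $\psi$ are smooth functions of $(t,\xx)$ and $(t,\xx,\mm)$, then $\vp$ is smooth.

{\rm(ii)} If $\ba,\bb\perp\nn$, then $f_\nn^{-2}e_\ba e_\bb\perp\mathbb V_\nn$.
\end{lemma}

\begin{proof}
The elements of $\mathbb V_\nn$ have zero mean. We apply the Lax-Milgram lemma on $(\BR\oplus\mathbb V_\nn)^\perp$, using \eqref{eq:gap}. It gives $\CH_\nn\vp-\psi\in\BR\oplus\mathbb V_\nn$, and this function is orthogonal to $\mathbb V_\nn$. Regularity in $\mm$ follows from $\vp=f_\nn(\psi+\mathrm{const}-\al\CK\vp)$. A local smooth choice of rotations reduces the dependence on $(t,\xx)$ to the case of a constant $\nn$. This proves (i).

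The rotation by $\pi$ about $\nn$ preserves $f_\nn$ and changes the sign of each element of $\mathbb V_\nn$. This proves (ii).
\end{proof}

On the Fourier mode $\xi$, the operator $\CS_\ve$ is multiplication by $\mathsf s(\sqrt\ve\xi\cdot\mm)$, where $\mathsf s(r)=\sin(r/2)/(r/2)$. Hence $\CK_\ve$ acts as $B(\sqrt\ve\xi)$, with
\[
B(\omega)=\mathsf s(\omega\cdot\mm)\,\CK\,\mathsf s(\omega\cdot\mm),\qquad\omega\in\BR^3.
\]

\begin{lemma}\label{lem:symbol}
In the operator norm of $L^2(\BS)$,
\begin{gather*}
\|B(\omega)\|\le C\la\omega\ra^{-1},\qquad\|B(\omega)-\CK\|\le C\min(|\omega|^2,1),\\
\|\na_\omega B(\omega)\|\le C\min(|\omega|,|\omega|^{-1}).
\end{gather*}
Moreover, $\na_\mm B(\omega)$ is bounded on $L^p(\BS)$ uniformly in $\omega$, for each $1<p<\infty$.
\end{lemma}

\begin{proof}
The operators $\CK$ and $\na_\mm\CK$ are bounded from $L^1(\BS)$ to $L^\infty(\BS)$. Since $|\mathsf s(r)|+|\mathsf s'(r)|\le C\la r\ra^{-1}$, we have
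\[
\|\mathsf s(\omega\cdot\mm)\|_{L^p(\BS)}+\|\mathsf s'(\omega\cdot\mm)\|_{L^p(\BS)}\le C\la\omega\ra^{-1/p}\quad\text{for }1<p<\infty.
\]
By H\"older's inequality, $\|B\|+\|\na_\omega B\|\le C\la\omega\ra^{-1}$, and the norm of $\na_\mm B$ on $L^p$ is at most $C\la\omega\ra\la\omega\ra^{-1/p}\la\omega\ra^{-1/p'}=C$. The remaining bounds follow from $\mathsf s(r)=1+O(r^2)$ and $\mathsf s'(r)=O(|r|)$.
\end{proof}

\section{Hilbert expansion}

\subsection{The formal expansion}

Taylor's formula gives, on smooth functions and to any order, $\CK_\ve=\CK+\ve\CK_1+\ve^2\CK_2+\cdots$, where
\[
\CK_1=\frac1{24}\big((\mm\cdot\na)^2\CK+\CK(\mm\cdot\na)^2\big).
\]
We look for formal series $f=\sum\ve^jf_j$ and $\vv=\sum\ve^j\vv_j$. Here $f_0=f_{\nn(t,\xx)}$, the $f_j$ with $j\ge1$ have zero mean, and $\na\cdot\vv_j=0$. By \eqref{eq:critical}, $\mu_\ve[f]=\lambda+\ve\sum\ve^j\nu_j$ with
\begin{align}
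\nu_0&=\CH_\nn f_1+\al\CK_1f_0,\label{eq:nu0}\\
\nu_j&=\CH_\nn f_{j+1}+\al\CK_1f_j-c_jf_0^{-2}f_1f_j+r_j\qquad(j\ge1).\label{eq:nuj}
\end{align}
Here $c_1=\frac12$, $c_j=1$ for $j\ge2$, and $r_j$ depends only on $f_0,\dots,f_{j-1}$. The system of order $\ve^j$ is
\begin{align}
&\pa_tf_j+\sum_{i+l=j}\big(\CT_{\vv_i}f_l-\dv_\mm(f_i\na_\mm\nu_l)\big)=0,\label{eq:fj}\\
&\pa_t\vv_j+\na p_j=\eta\na\cdot\DD_j+\sum_{i+l=j}\big(\zeta\na\cdot(M_{f_i}\DD_l)-\vv_i\cdot\na\vv_l+\Phi(f_i,\nu_l)\big).\label{eq:vj}
\end{align}
Adding a function of $(t,\xx)$ to $\nu_l$ changes only the pressure. So the $\nu_l$ need only be determined modulo such functions.

We record some identities. For a traceless matrix $\GG$ and $\ba\perp\nn$, let $q_\GG=\frac12\mm\cdot\GG\mm$, and let $\chi_\ba=\CD_\nn^{-1}e_\ba$ have zero mean. Since $\na_\mm q_\GG=(\II-\mm\mm)\GG^s\mm$ and $\GG^a\mm$ is divergence free on $\BS$,
\begin{align}\label{eq:stretch}
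\dv_\mm\big(f_\nn(\II-\mm\mm)\GG\mm\big)=-\CD_\nn q_\GG-e_{\GG^a\nn}.
\end{align}
Integrating by parts, we deduce that for every $\nu$
\begin{align}\label{eq:tau}
\tau(f_\nn,\nu):\GG=(\nu,\CD_\nn q_\GG)+(\nu,e_{\GG^a\nn}).
\end{align}
Furthermore,
\begin{align}\label{eq:pairings}
(\chi_\ba,e_\bb)=\gamma_1\ba\cdot\bb,\qquad(q_\GG,e_\bb)=-\gamma_2\,\bb\cdot\GG^s\nn.
\end{align}
The first identity follows from the axial symmetry. The second follows by differentiating $(q_\GG,f_\nn)=\frac12S_2\,\nn\cdot\GG\nn$ with respect to $\nn$.

\subsection{Derivation of the Ericksen-Leslie system}

\begin{lemma}\label{lem:Frank}
Let $E_F$ have the constants \eqref{eq:Frank}. For a smooth unit vector field $\nn$ and any $\bb\perp\nn(\xx)$, we have $\al(\CK_1f_\nn,e_\bb)=-\hh\cdot\bb$ at the point $\xx$.
\end{lemma}

\begin{proof}
By \eqref{eq:critical} and integration by parts,
\[
\frac\al2\la\CK_1f_\nn,f_\nn\ra=\frac1{24}\big\la(\mm\cdot\na)^2f_\nn,\lambda-\ln f_\nn\big\ra=\frac1{24}\int_\BT\int_\BS\frac{F'(r)^2}{F(r)}\big(\mm\cdot(\na\nn)\mm\big)^2\ud\mm\ud\xx.
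\]
The average of $(\mm\cdot(\na\nn)\mm)^2$ over the circle $\mm\cdot\nn=r$ is
\[
\frac{r^2(1-r^2)}2|\nn\times(\na\times\nn)|^2+\frac{(1-r^2)^2}8\Big((\na\cdot\nn)^2+(\nn\cdot\na\times\nn)^2+2\tr(\na\nn)^2\Big).
\]
Hence $\frac\al2\la\CK_1f_\nn,f_\nn\ra=\int_\BT E_F\ud\xx$. Since $\CK_1$ is symmetric, the lemma follows by varying $\nn$.
\end{proof}

\begin{proposition}\label{prop:EL}
Let $(\nn,\vv_0)$ be smooth, with $|\nn|=1$ and $\na\cdot\vv_0=0$. The equations \eqref{eq:nu0} and \eqref{eq:fj}--\eqref{eq:vj} with $j=0$ hold for some smooth $f_1$ of zero mean if and only if $(\nn,\vv_0)$ solves \eqref{eq:EL-v}--\eqref{eq:EL-n} with the coefficients \eqref{eq:Frank}--\eqref{eq:Leslie}. In this case $f_1^\bot$ is uniquely determined and $f_1^\top$ is free.
\end{proposition}

\begin{proof}
Write $\DD=\DD_0$. By \eqref{eq:stretch}, the equation \eqref{eq:fj} reads $e_\NN-\CD_\nn q_\DD+\CD_\nn\nu_0=0$. That is,
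\[
\nu_0=q_\DD-\chi_\NN\quad\text{modulo a function of }(t,\xx).
\]
By Lemmas \ref{lem:inverse} and \ref{lem:Frank}, the equation \eqref{eq:nu0} can be solved for $f_1^\bot$ exactly when $(\nu_0,e_\bb)=-\hh\cdot\bb$ for all $\bb\perp\nn$. In view of \eqref{eq:pairings}, this is \eqref{eq:EL-n}.

Next we compute the force. Modulo gradients, the $i$-th component of $-\int_\BS f_0\na\nu_0\ud\mm$ is $(\nu_0,e_{\pa_i\nn})=-\hh\cdot\pa_i\nn$, and this equals $(\na\cdot\sigma^E)_i+\pa_iE_F$. For traceless $\GG$, \eqref{eq:tau} and \eqref{eq:pairings} give
\[
\tau(f_0,\nu_0):\GG=(\CD_\nn q_\DD,q_\GG)+\gamma_2\NN\cdot\GG^s\nn-(\gamma_1\NN+\gamma_2\DD\nn)\cdot\GG^a\nn.
\]
Here $(\CD_\nn q_\DD,q_\GG)=\int_\BS f_0\,\DD\mm\cdot\GG^s\mm\ud\mm-M_{f_0}\DD:\GG$. The moments of an axially symmetric density are given by
\begin{align*}
\int_\BS f_0\,\DD\mm\cdot\GG^s\mm\ud\mm={}&S_2\DD\nn\cdot\GG^s\nn+\frac{1-S_2}3\DD:\GG,\\
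M_{f_0}\DD:\GG={}&S_4(\nn\cdot\DD\nn)(\nn\cdot\GG\nn)+\frac47(S_2-S_4)\DD\nn\cdot\GG^s\nn\\
&+\frac2{105}(7-10S_2+3S_4)\DD:\GG.
\end{align*}
Collecting terms, we obtain $\big(\eta\DD+\zeta M_{f_0}\DD+\tau(f_0,\nu_0)\big):\GG=\sigma^L:\GG$ with the coefficients \eqref{eq:Leslie}. So the two stresses differ by a multiple of $\II$, and \eqref{eq:vj} is \eqref{eq:EL-v}.
\end{proof}

\subsection{Existence of the expansion}

\begin{proposition}\label{prop:Hilbert}
Let $(\nn,\vv_0)$ be as in Theorem \ref{thm:main}. There are smooth functions $(f_j,\vv_j)$, $j\ge1$, on $[0,T]$ which satisfy \eqref{eq:nu0}--\eqref{eq:vj} at every order, with $f_j^\top=0$ and $\vv_j=0$ at $t=0$.
\end{proposition}

\begin{proof}
Suppose that the equations of order less than $j$ have been solved. Then $f_j^\bot$ is known, and these equations do not involve $f_j^\top$. We must find $f_j^\top=e_\ba$, $\vv=\vv_j$ and $f_{j+1}^\bot$. We write $\DD,\BOm$ for $\DD_j,\BOm_j$, and $P=\II-\nn\nn$. The letter $\ell$ stands for any affine function of $(\ba,\na\ba,\vv)$ with known smooth coefficients.

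\medskip
{\bf Step 1. Reduction to a linear system.}
By \eqref{eq:stretch}, the equation \eqref{eq:fj} is equivalent to
\begin{align}\label{eq:nu-j}
\nu_j=q_\DD-\chi_{\NN'}+\ell,\qquad\NN'=P\pa_t\ba-\BOm\nn,
\end{align}
modulo a function of $(t,\xx)$. Define $\CL\ba\perp\nn$ by $\CL\ba\cdot\bb=\al(\CK_1e_\ba,e_\bb)$ for $\bb\perp\nn$. This second order operator is formally symmetric on vector fields orthogonal to $\nn$. Since $\al\CK e_\ba=-e_\ba/f_\nn$, its principal symbol is the quadratic form
\[
\frac1{12}\int_\BS(\mm\cdot\xi)^2\frac{e_\ba^2}{f_\nn}\ud\mm\ge c|\xi|^2|\ba|^2.
\]

The equation \eqref{eq:nuj} can be solved for $f_{j+1}^\bot$ exactly when
\begin{align}\label{eq:solv}
(\nu_j,e_\bb)=\CL\ba\cdot\bb+\ell\cdot\bb\quad\text{for all }\bb\perp\nn.
\end{align}
Indeed, the only term which is not affine in $\ba$ is $f_0^{-2}e_\ba^2$, for $j=1$, and it drops out by Lemma \ref{lem:inverse}(ii). By \eqref{eq:pairings} and \eqref{eq:nu-j}, the condition \eqref{eq:solv} means $\gamma_1\NN'+\gamma_2P\DD\nn=-\CL\ba+\ell$.

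For traceless $\GG,\GG'$, let $\mathsf M\GG=\GG^a\nn-\frac{\gamma_2}{\gamma_1}P\GG^s\nn$ and
\[
\mathsf A\GG:\GG'=\eta\GG^s:\GG'+\zeta M_{f_0}\GG^s:\GG'+(\CD_\nn q_\GG,q_{\GG'})-\frac{\gamma_2^2}{\gamma_1}P\GG^s\nn\cdot P\GG'^s\nn.
\]
We insert \eqref{eq:nu-j} and \eqref{eq:solv} into \eqref{eq:tau} and \eqref{eq:vj}, and eliminate $\NN'$. The result is
\begin{align}
P\pa_t\ba&=-\gamma_1^{-1}\CL\ba+\mathsf M\na\vv+P\ell,\label{eq:lin-a}\\
\pa_t\vv+\na p&=\na\cdot\big(\mathsf A\na\vv+\mathsf M^T\CL\ba+\ell\big)+(\na\nn)^T\CL\ba+\ell,\qquad\na\cdot\vv=0.\label{eq:lin-v}
\end{align}
By \eqref{eq:pairings} and the Cauchy-Schwarz inequality,
\[
\gamma_2^2(\bb\cdot\GG^s\nn)^2=(\CD_\nn q_\GG,\chi_\bb)^2\le(\CD_\nn q_\GG,q_\GG)\,\gamma_1|\bb|^2.
\]
Taking $\bb=P\GG^s\nn$, we find
\begin{align}\label{eq:dissipation}
\mathsf A\GG:\GG\ge\eta|\GG^s|^2.
\end{align}

\medskip
{\bf Step 2. Solution of the linear system.}
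To remove the constraint $\ba\perp\nn$, we replace $P\pa_t\ba$ by $\pa_t\ba+(\pa_t\nn\cdot\ba)\nn$ and $\CL\ba$ by $\CL P\ba-\nn\Delta(\nn\cdot\ba)$. Then $\nn\cdot\ba$ solves a homogeneous heat equation, so it vanishes if it does initially. The new $\CL$ is symmetric and strongly elliptic on $\BR^3$-valued fields. By G\aa rding's inequality, $\la(\CL+\Lambda)\ba,\ba\ra$ is equivalent to $\|\ba\|_1^2$ for large $\Lambda$.

Add $\delta\Delta^2\ba$ and $\delta\Delta^2\vv$ to the left sides. All other spatial terms have order at most three. So for $\delta>0$ the linear system has a smooth solution on $[0,T]$ with zero initial data. Let
\[
E_s=\sum_{|\beta|\le s}\Big(\|\pa^\beta\vv\|^2+\la(\CL+\Lambda)\pa^\beta\ba,\pa^\beta\ba\ra\Big).
\]
We apply $\pa^\beta$ to the two equations and test with $(\CL+\Lambda)\pa^\beta\ba$ and $\pa^\beta\vv$. The two terms $\pm\la\mathsf M\na\pa^\beta\vv,\CL\pa^\beta\ba\ra$ cancel.

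The terms $\pa^\beta\ell$ and the commutators of $\pa^\beta$ with $\CL$, $\mathsf M\na$, $\mathsf A\na$, $\mathsf M^T\CL$ and $(\na\nn)^T\CL$ are bounded in $L^2$ by $C(1+E_s^{1/2})$. The term containing $\pa_t\CL$ is at most $CE_s$. G\aa rding's inequality for $(\CL+\Lambda)\Delta^2$ shows that the regularizing terms contribute at most $C\delta E_s$. By \eqref{eq:dissipation} and Young's inequality,
\[
\frac{d}{dt}E_s+c\sum_{|\beta|\le s}\big(\|\na\pa^\beta\vv\|^2+\|\CL\pa^\beta\ba\|^2\big)\le C_s(1+E_s),
\]
uniformly in $\delta\le1$. Letting $\delta\to0$, we obtain a smooth solution of \eqref{eq:lin-a}--\eqref{eq:lin-v}. Now \eqref{eq:nu-j} defines $\nu_j$, and Lemma \ref{lem:inverse}(i) gives $f_{j+1}^\bot$. The induction starts from Proposition \ref{prop:EL}.
\end{proof}

\section{Uniform estimates for the remainder}

In this section $\ve$ is small. Constants may depend on $\al,F,\eta,\zeta,T,J$ and $(\nn,\vv_0)$, but not on $\ve$ or $t$.

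\subsection{The system for the remainder}

We have $f_A\ge c>0$. The functions $f_A$, $\vv_A$ and
\[
\nu_A=\ve^{-1}(\mu_\ve[f_A]-\lambda)=\sum_{j<J}\ve^j\nu_j+O(\ve^J)
\]
are bounded with all their derivatives. By Proposition \ref{prop:Hilbert}, $(f_A,\vv_A)$ solves \eqref{eq:DO-f}--\eqref{eq:DO-v} up to errors which are $O(\ve^J)$ in every $C^k$ norm. Set
\[
\vp=f^\ve-f_A,\qquad\uu=\vv^\ve-\vv_A,\qquad\CH^\ve=f_A^{-1}+\al\CK_\ve,\qquad\nu_\vp=\ve^{-1}\CH^\ve\vp.
\]
For any first order derivative $\pa$ in $\xx$ or $\mm$, we have the exact identities
\begin{align}
f_A\pa\nu_\vp&=\ve^{-1}\big(\pa\vp-\vp\,\pa\ln f_A+\al f_A\pa\CK_\ve\vp\big),\label{eq:lin-flux}\\
\ve^{-1}f^\ve\pa\mu_\ve[f^\ve]&=f_A\pa\nu_A+f_A\pa\nu_\vp+\vp\,\pa\nu_A+\al\ve^{-1}\vp\,\pa\CK_\ve\vp.\nonumber
\end{align}
Let $\Sigma\uu=(\eta+\zeta M_{f_A})(\na\uu)^s$. Then $\vp$ has zero mean, $\na\cdot\uu=0$, and
\begin{align}
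&\pa_t\vp+(\vv_A+\zz)\cdot\na\vp+\CT_\uu f_A=\dv_\mm(f_A\na_\mm\nu_\vp)+g,\label{eq:R-f}\\
&\pa_t\uu+\na p=\na\cdot\Sigma\uu+\Phi(f_A,\nu_\vp)+\rr.\label{eq:R-v}
\end{align}
Here $\zz=\uu$, $g=g_0+g_1+g_2$ and $\rr=\rr_0+\rr_1+\rr_2$. The terms $g_0,\rr_0$ are the errors of order $\ve^J$, and $g_0$ has zero mean. The linear terms are
\begin{align*}
g_1&=\dv_\mm\big(\vp\na_\mm\nu_A-\vp(\II-\mm\mm)(\na\vv_A)\mm\big),\\
\rr_1&=\na\cdot\big(\zeta M_\vp(\na\vv_A)^s-\uu\otimes\vv_A-\vv_A\otimes\uu\big)+\Phi(\vp,\nu_A),
\end{align*}
and the quadratic terms are
\begin{align*}
g_2&=\dv_\mm\big(\al\ve^{-1}\vp\na_\mm\CK_\ve\vp-\vp(\II-\mm\mm)(\na\uu)\mm\big),\\
\rr_2&=\na\cdot\big(\zeta M_\vp(\na\uu)^s-\uu\otimes\uu\big)+\al\ve^{-1}\Phi(\vp,\CK_\ve\vp).
\end{align*}
By Lemma \ref{lem:symbol}, the operators $\na_\mm\CK_\ve$ and $\sqrt\ve\,\na\CK_\ve$ are bounded on $L^2$ uniformly in $\ve$. In particular, \eqref{eq:lin-flux} gives
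\begin{align}\label{eq:grad-m}
\|\na_\mm\vp\|\le C\big(\ve\|\na_\mm\nu_\vp\|+\|\vp\|\big).
\end{align}

\subsection{Coercivity}

The form of $\CH^\ve$ controls a truncated gradient, which we measure by
\begin{align}\label{eq:semi}
[\vp]^2=\frac1\ve\int_{|z|\le1}\|\vp(\cdot+\sqrt\ve z)-\vp\|^2\ud z\simeq\sum_\xi\min(|\xi|^2,\ve^{-1})\|\hat\vp(\xi)\|^2_{L^2(\BS)}.
\end{align}
We use the same notation for functions of $\xx$ alone. If $\Gamma(\xx)$ is a Lipschitz function with values in bounded operators, then the first expression shows that
\begin{align}\label{eq:mult}
[\Gamma\vp]\le\|\Gamma\|_{L^\infty}[\vp]+C\|\na\Gamma\|_{L^\infty}\|\vp\|.
\end{align}
The decomposition $\vp=\vp^\top+\vp^\bot$ is taken pointwise, with respect to $\nn(t,\xx)$.

\begin{lemma}\label{lem:coercive}
There are $\Lambda,c>0$ such that $\CE(\vp)=\la\nu_\vp,\vp\ra+\Lambda\|\vp\|^2$ satisfies
\[
c\big(\|\vp\|^2+[\vp]^2+\ve^{-1}\|\vp^\bot\|^2\big)\le\CE(\vp)\le C\ve^{-1}\|\vp\|^2.
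\]
\end{lemma}

\begin{proof}
The upper bound is clear. For the lower bound, write $\CS=\CS_\ve$ and $w=f_\nn^{-1}$, and introduce the nonnegative quadratic form
\begin{align*}
I(\vp)&=\frac1\ve\big(\|\vp\|^2-\|\CS\vp\|^2\big)\\
&=\frac1{2\ve}\iint_{|s|,|s'|\le\frac12}\big\|\vp(\xx+\sqrt\ve s\mm,\mm)-\vp(\xx+\sqrt\ve s'\mm,\mm)\big\|^2\ud s\ud s'.
\end{align*}

\medskip
{\bf Step 1. The part outside the kernel.}
The operator $\CS$ is symmetric, and $f_A^{-1}=\CS w+O(\ve)$ uniformly. Hence
\[
\la\CH^\ve\vp,\vp\ra=\la\CH_\nn\CS\vp,\CS\vp\ra+\big\la w,\CS(\vp^2)-(\CS\vp)^2\big\ra+O(\ve)\|\vp\|^2.
\]
By Jensen's inequality $\CS(\vp^2)-(\CS\vp)^2\ge0$ pointwise, and its integral is $\ve I(\vp)$. Together with \eqref{eq:gap} this gives
\[
\la\nu_\vp,\vp\ra+C\|\vp\|^2\ge c\big(\ve^{-1}\|(\CS\vp)^\bot\|^2+I(\vp)\big).
\]
Since $-\frac14\le\mathsf s\le1$, we have $(1-\mathsf s)^2\le2(1-\mathsf s^2)$, and so $\|\vp-\CS\vp\|^2\le2\ve I(\vp)$. Also $I(\vp^\top)\le2I(\vp)+2\ve^{-1}\|\vp^\bot\|^2$ and $[\vp^\bot]^2\le C\ve^{-1}\|\vp^\bot\|^2$. Therefore
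\[
\ve^{-1}\|\vp^\bot\|^2+[\vp^\bot]^2+I(\vp^\top)\le C\big(\la\nu_\vp,\vp\ra+C\|\vp\|^2\big).
\]

\medskip
{\bf Step 2. The part in the kernel.}
Write $\vp^\top=\mathbf E\cdot\ba(\xx)$, where $\mathbf E=F'(\mm\cdot\nn)\mm$ and $\ba\perp\nn$. Then $\|\ba\|\le C\|\vp\|$. By \eqref{eq:mult}, it remains to prove the Korn type inequality
\begin{align}\label{eq:Korn}
[\ba]\le C\big(I(\mathbf E\cdot\ba)^{1/2}+\|\ba\|\big).
\end{align}

Suppose first that $\nn$ is constant, and allow any $\ba(\xx)\in\BR^3$. We have
\[
1-\mathsf s(\omega\cdot\mm)^2\ge c\min(|\omega|^2,1)\Big(\frac\omega{|\omega|}\cdot\mm\Big)^2.
\]
Since $F'$ does not vanish on some interval, compactness gives
\[
\int_\BS(\ee\cdot\mm)^2F'(\mm\cdot\nn)^2|\mm\cdot\bb|^2\ud\mm\ge c|\bb|^2\quad\text{for all }\ee,\nn\in\BS,\ \bb\in\mathbb C^3.
\]
Plancherel's formula now yields $c_1[\ba]\le I(\mathbf E\cdot\ba)^{1/2}$.

In general, take a finite partition of unity $\{\theta_i\}$, independent of $\ve$ and $t$. Take cutoffs $\tilde\theta_i$ equal to $1$ on $\operatorname{supp}\theta_i$, with supports so small that $|\tilde\theta_i(\mathbf E-\mathbf E_i)|\le\delta$. Here $\mathbf E_i$ is $\mathbf E$ frozen at a point of $\operatorname{supp}\theta_i$. The form $I$ satisfies $I(\cdot)\le C[\cdot]^2$, and $I^{1/2}$ satisfies \eqref{eq:mult} for scalar $\Gamma$. Thus
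\begin{align*}
c_1[\theta_i\ba]\le I(\mathbf E_i\cdot\theta_i\ba)^{1/2}&\le I(\theta_i\mathbf E\cdot\ba)^{1/2}+C\big[\tilde\theta_i(\mathbf E-\mathbf E_i)\cdot\theta_i\ba\big]\\
&\le I(\mathbf E\cdot\ba)^{1/2}+C\delta[\theta_i\ba]+C_\delta\|\ba\|.
\end{align*}
We fix $\delta$ small and sum over $i$ to obtain \eqref{eq:Korn}.
\end{proof}

\subsection{The key lemma}

The first estimate below is the analogue of the key lemma of \cite{WZZ2}.

\begin{lemma}\label{lem:key}
Let $\vp$ have zero mean. For every $\delta>0$,
\begin{align}
\ve^{-1}\big|\big\la\vp\,(\pa_t+\vv_A\cdot\na)f_A^{-1},\vp\big\ra\big|&\le\delta\|\na_\mm\nu_\vp\|^2+C_\delta\CE(\vp),\label{eq:key1}\\
\ve^{-1}|\la\vv_A\cdot\na\vp,\CK_\ve\vp\ra|&\le C\CE(\vp).\label{eq:key2}
\end{align}
\end{lemma}

\begin{proof}
We have $(\pa_t+\vv_A\cdot\na)f_A^{-1}=-\varpi+O(\ve)$, where $\varpi=f_\nn^{-2}e_{\dot\nn}$ and $\dot\nn=\pa_t\nn+\vv_0\cdot\na\nn$. By Lemma \ref{lem:inverse}(ii), $\varpi\vp^\top\perp\mathbb V_\nn$ at each point. Hence
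\[
\la\varpi\vp,\vp\ra=2\la\varpi\vp^\top,\vp\ra+\la\varpi\vp^\bot,\vp^\bot\ra.
\]
By Lemma \ref{lem:coercive}, the last term is at most $C\ve\CE(\vp)$ in absolute value.

Let $\psi=\CH_\nn^{-1}(\varpi\vp^\top)$. It is the image of $\vp$ under an operator of finite rank on $L^2(\BS)$ which depends smoothly on $(t,\xx)$. So $\|\psi\|\le C\|\vp\|$ and $[\psi]\le C\CE(\vp)^{1/2}$, by \eqref{eq:mult}. Since $\vp$ has zero mean,
\[
\la\varpi\vp^\top,\vp\ra=\la\psi,\CH_\nn\vp\ra=\ve\la\psi,\nu_\vp\ra-\la\psi,(f_A^{-1}-f_\nn^{-1})\vp\ra-\al\la\psi,(\CK_\ve-\CK)\vp\ra.
\]
As $\psi$ has zero mean, the first term on the right is bounded by $C\ve\|\vp\|\|\na_\mm\nu_\vp\|$. The second is bounded by $C\ve\|\vp\|^2$. By Lemma \ref{lem:symbol} and \eqref{eq:semi}, the third is bounded by $C\ve[\psi][\vp]$. This proves \eqref{eq:key1}.

Since $\vv_A\cdot\na$ is skew-symmetric, $2\la\vv_A\cdot\na\vp,\CK_\ve\vp\ra=\la[\CK_\ve,\vv_A\cdot\na]\vp,\vp\ra$. The Fourier coefficient of $[\CK_\ve,\vv_A\cdot\na]\vp$ at $\xi$ is
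\[
\sum_{\xi'}i\,\hat\vv_A(\xi-\xi')\cdot\xi'\,\big(B(\sqrt\ve\xi)-B(\sqrt\ve\xi')\big)\hat\vp(\xi').
\]
Let $b(\xi)=1+\min(|\xi|,\ve^{-1/2})$. We claim that
\[
|\xi'|\,\|B(\sqrt\ve\xi)-B(\sqrt\ve\xi')\|\le C\ve\la\xi-\xi'\ra^3b(\xi)b(\xi').
\]
If $|\xi-\xi'|\le|\xi'|/2$, the bound for $\na_\omega B$ shows that the left side is at most $C|\xi-\xi'|\min(\ve|\xi'|^2,1)$, and $b(\xi)$ is comparable to $b(\xi')$. Otherwise $|\xi|,|\xi'|\le3|\xi-\xi'|$, and the bound for $B-\CK$ gives $C\ve|\xi-\xi'|^3$. The claim is proved. As $\sum\la\xi\ra^3|\hat\vv_A(\xi)|\le C$, Young's convolution inequality and Lemma \ref{lem:coercive} give \eqref{eq:key2}.
\end{proof}

\subsection{Uniform energy estimates}

We begin with \eqref{eq:R-f}--\eqref{eq:R-v} for general $\zz,g,\rr$. Let $\|g\|_*$ be the norm of $L^2(\BT;H^{-1}(\BS))$, and put
\[
E(\vp,\uu)=\CE(\vp)+\|\uu\|^2,\qquad D(\vp,\uu)=\|\na_\mm\nu_\vp\|^2+\|\na\uu\|^2.
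\]

\begin{lemma}\label{lem:linear}
Let $(\vp,\uu)$ be a solution of \eqref{eq:R-f}--\eqref{eq:R-v} with the regularity stated in Theorem \ref{thm:main}. Suppose that $\vp$ and $g$ have zero mean and that $\uu,\zz$ are divergence free. Then
\[
\frac d{dt}E+cD\le C\big(1+\ve^{-3/2}\|\zz\|_{L^\infty}\big)E+C\big(\|g\|_*^2+\|\rr\|_{H^{-1}}^2\big).
\]
\end{lemma}

\begin{proof}
We test \eqref{eq:R-f} with $2\nu_\vp$ and \eqref{eq:R-v} with $2\uu$. The singular coupling terms $\la\CT_\uu f_A,\nu_\vp\ra$ and $\la\uu,\Phi(f_A,\nu_\vp)\ra$ cancel by \eqref{eq:duality}. Hence
\begin{align*}
&\frac d{dt}\big(\la\nu_\vp,\vp\ra+\|\uu\|^2\big)+2\la f_A\na_\mm\nu_\vp,\na_\mm\nu_\vp\ra+2\la\Sigma\uu,\na\uu\ra\\
&=\frac1\ve\big\la\vp\,(\pa_t+(\vv_A+\zz)\cdot\na)f_A^{-1},\vp\big\ra-\frac{2\al}\ve\la(\vv_A+\zz)\cdot\na\vp,\CK_\ve\vp\ra+2\la g,\nu_\vp\ra+2\la\rr,\uu\ra.
\end{align*}
The last two terms on the left are bounded below by $cD$. The terms containing $\zz$ are at most $C\ve^{-3/2}\|\zz\|_{L^\infty}\|\vp\|^2$, because $\la\zz\cdot\na\vp,\CK_\ve\vp\ra=-\la\zz\vp,\na\CK_\ve\vp\ra$. The other singular terms are covered by Lemma \ref{lem:key}. Since $g$ has zero mean, $|\la g,\nu_\vp\ra|\le C\|g\|_*\|\na_\mm\nu_\vp\|$.

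Next we test \eqref{eq:R-f} with $2\vp$ and use \eqref{eq:grad-m}. This gives
\[
\frac d{dt}\|\vp\|^2\le C\|\uu\|_1\|\vp\|+C\big(\|\na_\mm\nu_\vp\|+\|g\|_*\big)\big(\ve\|\na_\mm\nu_\vp\|+\|\vp\|\big).
\]
We multiply this by $\Lambda$, add it to the previous identity, and apply Young's inequality. The lemma follows for small $\delta$ and $\ve$.
\end{proof}

For the remainder itself we introduce
\[
\Ef=\sum_{|\beta|\le3}\ve^{2|\beta|}E(\pa^\beta\vp,\pa^\beta\uu),\qquad\Ff=\sum_{|\beta|\le3}\ve^{2|\beta|}D(\pa^\beta\vp,\pa^\beta\uu),
\]
where $\pa^\beta$ acts on $\xx$ only. Let $X^2=\|\vp\|_3^2+\|\uu\|_3^2$ and $Y^2=X^2+\|\na_\mm\vp\|_3^2+\|\na\uu\|_3^2$. By Lemma \ref{lem:coercive} and \eqref{eq:grad-m},
\begin{align}\label{eq:XY}
X^2\le C\ve^{-6}\Ef,\qquad Y^2\le C\ve^{-6}(\Ef+\Ff).
\end{align}

\begin{lemma}\label{lem:nonlinear}
We have
\begin{align}\label{eq:product}
\|\vp\na_\mm\CK_\ve\vp\|_3\le C\|\vp\|_3\big(\|\vp\|_3+\|\na_\mm\vp\|_3\big).
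\end{align}
Moreover, for $|\beta|\le3$,
\[
\|\pa^\beta g_2\|_*+\|[\pa^\beta,\uu\cdot\na]\vp\|+\|\pa^\beta\rr_2\|_{H^{-1}}\le CXY+C\ve^{-1}X\big(X+\|\na_\mm\vp\|_3\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:symbol} with $p=4$, the $L^2(\BS)$ norm of the Fourier coefficient of $\vp\na_\mm\CK_\ve\vp$ at $\xi$ is at most
\[
C\sum_{\xi'}\|\hat\vp(\xi-\xi')\|_{L^4(\BS)}\|\hat\vp(\xi')\|_{L^4(\BS)}.
\]
Since $H^3(\BT)$ is an algebra, $\|\vp\na_\mm\CK_\ve\vp\|_3\le C\sum_\xi\la\xi\ra^6\|\hat\vp(\xi)\|_{L^4(\BS)}^2$. Now \eqref{eq:product} follows from Ladyzhenskaya's inequality on $\BS$.

This estimate controls the first term of $g_2$ and the stress $\tau(\vp,\CK_\ve\vp)$. The algebra property of $H^2(\BT)$ gives $\|\int_\BS\vp\na\CK_\ve\vp\ud\mm\|_2\le CX^2$. The standard product and commutator estimates in $\xx$ give $\|\vp\na\uu\|_3\le CXY$ and $\|\uu\otimes\uu\|_3+\|[\pa^\beta,\uu\cdot\na]\vp\|\le CX^2$. These bounds cover all the terms.
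\end{proof}

\begin{proposition}\label{prop:energy}
As long as the solution exists in $[0,T]$,
\[
\frac d{dt}\Ef+c\Ff\le C\big(\Ef+\ve^{2J}\big)+C\ve^{-9/2}\Ef^{3/2}+C\ve^{-14}\Ef(\Ef+\Ff).
\]
\end{proposition}

\begin{proof}
The pair $(\pa^\beta\vp,\pa^\beta\uu)$ solves \eqref{eq:R-f}--\eqref{eq:R-v} with $\zz=\uu$ and with the sources
\begin{align*}
g_\beta={}&\pa^\beta g-[\pa^\beta,(\vv_A+\uu)\cdot\na]\vp-\big(\pa^\beta\CT_\uu f_A-\CT_{\pa^\beta\uu}f_A\big)\\
&+\dv_\mm\big(\pa^\beta(f_A\na_\mm\nu_\vp)-f_A\na_\mm\nu_{\pa^\beta\vp}\big),\\
\rr_\beta={}&\pa^\beta\rr+\na\cdot[\pa^\beta,\Sigma]\uu+\pa^\beta\Phi(f_A,\nu_\vp)-\Phi(f_A,\nu_{\pa^\beta\vp}).
\end{align*}
Each term of $g_\beta$ has zero mean.

Consider first the commutators which contain $\nu$. In \eqref{eq:lin-flux}, the term $\pa\vp$ has a constant coefficient, and $\CK_\ve$ commutes with $\pa^\beta$. Therefore these commutators are bounded, in $\|\cdot\|_*$ and in $H^{-1}$ respectively, by $C\ve^{-1}\|\vp\|_{|\beta|-1}$. They are absent if $\beta=0$. The other linear terms are bounded by $C(\|\vp\|_{|\beta|}+\|\uu\|_{|\beta|})$. With Lemma \ref{lem:nonlinear} and \eqref{eq:XY} we obtain
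\begin{align*}
\sum_{|\beta|\le3}\ve^{2|\beta|}\big(\|g_\beta\|_*^2+\|\rr_\beta\|_{H^{-1}}^2\big)&\le C\big(\ve^{2J}+\Ef+\ve^{-2}X^2Y^2\big)\\
&\le C\big(\ve^{2J}+\Ef+\ve^{-14}\Ef(\Ef+\Ff)\big).
\end{align*}
Finally $\|\uu\|_{L^\infty}\le CX\le C\ve^{-3}\Ef^{1/2}$. We apply Lemma \ref{lem:linear} for each $\beta$, multiply by $\ve^{2|\beta|}$ and sum.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first solve the remainder system locally for fixed $\ve$. By \eqref{eq:lin-flux}, the principal part of \eqref{eq:R-f} is $\pa_t+(\vv_A+\uu)\cdot\na-\ve^{-1}\Delta_\mm$. Since $\int_\BS\na_\mm\vp\otimes\mm\ud\mm=\int_\BS(3\mm\mm-\II)\vp\ud\mm$, we have $\|\Phi(f_A,\nu_\vp)\|_2\le C_\ve\|\vp\|_3$. In the same way, \eqref{eq:product} is not needed for the quadratic stress, which obeys $\|\tau(\vp,\CK_\ve\vp)\|_3\le CX^2$ by the $L^2$ bound for $\na_\mm\CK_\ve$.

Apply $\pa^\beta$, $|\beta|\le3$, to the equations and test with $\pa^\beta\vp$ and $\pa^\beta\uu$. The dissipation is $\ve^{-1}\|\na_\mm\vp\|_3^2+c\|\na\uu\|_3^2$. By the estimates in Lemma \ref{lem:nonlinear}, there is $\delta_0>0$, independent of $\ve$, such that
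\[
\frac d{dt}X^2+cY^2\le C_\ve\quad\text{as long as }X\le\delta_0.
\]
For $s>3$, the tame versions of the same product estimates give
\[
\frac d{dt}\big(\|\vp\|_s^2+\|\uu\|_s^2\big)+c\big(\|\na_\mm\vp\|_s^2+\|\na\uu\|_s^2\big)\le C_{\ve,s}(1+Y^2)\big(1+\|\vp\|_s^2+\|\uu\|_s^2\big).
\]
These inequalities also hold for the Galerkin approximations by Fourier modes and spherical harmonics. Hence there is a local solution with the stated regularity, and it can be continued as long as $X\le\delta_0/2$. Uniqueness follows from the $L^2$ estimate for the difference of two solutions. The drift in $\mm$ in \eqref{eq:DO-f} is bounded, so testing with the negative part of $f^\ve$ shows that $f^\ve\ge0$.

By Lemma \ref{lem:coercive} and the assumption on the data, $\Ef(0)\le CE_0^2\ve^{2J+1}$. Let $T_\ve\le T$ be the supremum of the times up to which the solution exists and satisfies $\Ef\le\ve^{15}$. On $[0,T_\ve)$ we have $X\le C\ve^{9/2}\le\delta_0/2$ by \eqref{eq:XY}. For small $\ve$, Proposition \ref{prop:energy} then reduces to
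\[
\frac d{dt}\Ef+\frac c2\Ff\le C\big(\Ef+\ve^{2J}\big).
\]
Gronwall's inequality gives $\Ef\le E_1\ve^{2J}$ on $[0,T_\ve)$, with $E_1$ independent of $\ve$. Since $2J\ge16$, this is less than $\frac12\ve^{15}$ when $\ve$ is small. By continuity $T_\ve=T$, and the solution exists on all of $[0,T]$. Finally, \eqref{eq:XY} gives $X\le C\ve^{J-3}$, which is the required estimate. \qed

\end{document}
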